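**The Painlevé property and algebraic integrability of semi-quasihomogeneous systems**

Claude

*Autonomous unpublished manuscript*

**Abstract**

The question whether the Painlevé property implies integrability is studied for semi-quasihomogeneous polynomial systems of any dimension. Suppose that such a system is divergence free and that its principal part has an isolated zero. It is proved that the general solution consists of abelian functions if and only if all solutions are meromorphic with $O(r^2)$ poles in the disk of radius $r$. No first integral is assumed. In the Hamiltonian case, a complete set of commuting polynomial integrals is obtained, and the system is algebraically completely integrable. The proof turns the density of poles into a metric on the anticanonical bundle of a compactified space of initial conditions. Its last step uses the recently proved existence of good minimal models.

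## 1 Introduction

Let $x_1,\dots,x_m$ have positive integer weights $p_1,\dots,p_m$. We consider polynomial systems
$$\frac{dx_i}{dz}=f_i(x)+g_i(x),\qquad i=1,\dots,m,\tag{1.1}$$
under three assumptions.

**(A1)** Each $f_i$ is quasihomogeneous of weighted degree $p_i+1$, each $g_i$ has weighted degree at most $p_i$, and $f\neq0$.

**(A2)** There are nonconstant polynomial first integrals $I_1,\dots,I_l$ such that $f$ and the principal (highest degree) parts of the $I_j$ vanish simultaneously only at $x=0$.

**(A3)** The divergence of $f+g$ is zero.

The main case is $l=0$, where (A2) says that $f$ has an isolated zero. It includes the Hamiltonian systems
$$\frac{dx_i}{dz}=\frac{\partial H}{\partial x_{n+i}},\qquad \frac{dx_{n+i}}{dz}=-\frac{\partial H}{\partial x_i},\qquad i=1,\dots,n,\tag{1.2}$$
that satisfy the following condition.

**(H)** The sum $p_i+p_{n+i}=s$ is independent of $i$, the polynomial $H$ has weighted degree $s+1$, and its principal part has an isolated critical point.

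Chiba [C1] studied the first, second and fourth Painlevé equations on weighted projective spaces. On the divisor at infinity he found the autonomous Hamiltonians
$$2x^2-8y^3-4y,\qquad x^2-y^4-y^2,\qquad x^2y-xy^2-2xy,$$
whose level curves form elliptic fibrations. They satisfy (H). So do the higher Painlevé Hamiltonians discussed in [C3, Sec.1], when the independent variables are frozen. With one degree of freedom, the fibration is given by $H$ itself. With more degrees of freedom, the other integrals have to be found, and our aim is to deduce their existence from the analytic behavior of solutions.

We say that (1.1) has the *Painlevé property* if every solution is meromorphic on $\mathbb C$. We say that it has *quadratic growth* if, for a non-pluripolar set of initial values, the solution has $O(r^2)$ poles in $|z|\le r$. No uniformity is required. An open set of real initial values, for example, is non-pluripolar.

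**Theorem 1.1.** Under (A1)–(A3), the following are equivalent.

**(a)** The system (1.1) has the Painlevé property and quadratic growth.

**(b)** For all initial values outside an algebraic hypersurface, the solution is the restriction of abelian functions to a straight line.

**(c)** The algebra $R$ of polynomial first integrals is finitely generated. The vector field extends to a smooth quasi-projective variety $E$ that contains $\mathbb C^m$ as a Zariski open set, and $E\to\operatorname{Spec}R$ is a projective morphism with connected fibers. A general fiber $F$ has trivial canonical bundle, and the flow on $F$ is a one-parameter subgroup of the abelian variety $\operatorname{Aut}^0(F)$.

**Theorem 1.2.** Suppose that (1.2) satisfies (H) and has the Painlevé property and quadratic growth. Then it is algebraically completely integrable. That is, $R$ is Poisson commutative of transcendence degree $n$, a general common level set of $R$ is an affine part of an $n$-dimensional abelian variety, and the Hamiltonian flows of $R$ are linear on it.

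Both theorems use the existence of good minimal models, proved in the 2026 preprints [OA, HJL]. It enters only in Sec.4.4. The next result does not depend on it.

**Theorem 1.3.** Under the assumptions of Thm.1.2 with $n\ge2$, there is a rational first integral algebraically independent of $H$.

Neither (A2) nor (A3) can be dropped. The system $x_1'=x_2$, $x_2'=x_1x_3$, $x_3'=x_4$, $x_4'=0$ with weights $(1,2,2,3)$ violates only (A2), and it is solved by Airy functions. The equation $x'=x^2+1$ violates only (A3). Quadratic growth is necessary for (b). We do not know whether it follows from the Painlevé property under (A1)–(A3).

The link between meromorphic solutions and integrability goes back to Kowalevski [Kw]; see [Au]. Yoshida [Y] and Adler and van Moerbeke [AM] derived restrictions on Laurent series solutions from algebraic integrability. The converse results in [AM, AMV] start from a system that already has enough first integrals. Ercolani and Siggia [ES] proposed to obtain integrability from the phase space completed by Laurent series. Dimension two is treated by Guillot [G], partial results in dimension three are due to Rebelo and Reis [RR], and particular families have been integrated case by case [CMV]. We know of no earlier theorem that produces the integrals in arbitrary dimension.

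In Sec.2, the set of all solutions is made into an algebraic variety. Its quotient $D$ by the scaling compactifies the space of initial conditions and replaces the weighted blow-ups of [C1, C2]. The divisor $L$ at infinity is proportional to $-K_D$, and $H^q(D,\mathcal O(L))=0$ for $q\ge2$. The quotient is modeled on Hausel's compactification [H], and the vanishing is a weight argument of the kind used by Teleman [T].

In Sec.3, the density of poles is shown to define a semipositive metric on $L$ whose Lelong numbers vanish.

In Sec.4, we prove that $L$ is semiample. The main point is that the vector field gives a nonzero class in $H^1(Y,\mathcal O(L))$ on certain invariant subvarieties $Y$, which forces a negative Euler characteristic. The use of the hard Lefschetz theorem to pass from Euler characteristics to divisors comes from [DPS, V, LP, LMPTX]. Extension theorems for metrics without Lelong numbers were applied to abundance in [GM].

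In Sec.5, the three theorems are deduced.

## 2 The space of solutions

### 2.1 Homogenization and local charts

Introduce a variable $\varepsilon$ of weight $1$, and put
$$F_i(x,\varepsilon)=\varepsilon^{p_i+1}(f_i+g_i)(\varepsilon^{-p_1}x_1,\dots,\varepsilon^{-p_m}x_m).$$
The polynomial system
$$\frac{dx}{dz}=F(x,\varepsilon),\qquad\frac{d\varepsilon}{dz}=0\tag{2.1}$$
is quasihomogeneous and divergence free. We denote its vector field by $X$.

Homogenize each $I_j$ in the same way. Let $d_j$ be its degree, let $d$ be a common multiple of the $d_j$, and put
$$h=\Bigl(|\varepsilon|^{2d}+\sum_j|I_j|^{2d/d_j}\Bigr)^{1/2d},\qquad \|x\|=\max_i|x_i|^{1/p_i}.$$
The function $h$ is constant along solutions. By (A2), the origin is the only zero of $X$ with $h=0$.

**Lemma 2.1.** Suppose that the solutions of (1.1) with initial values outside an algebraic hypersurface are meromorphic on $\mathbb C$. Then the solution $x(z;x_0,\varepsilon)$ of (2.1) is meromorphic on $\mathbb C\times\mathbb C^{m+1}$. In particular, every solution of (2.1) is meromorphic on $\mathbb C$.

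**Proof.** The function is holomorphic near $\{0\}\times\mathbb C^{m+1}$. By scaling, it is meromorphic in $z\in\mathbb C$ for each $(x_0,\varepsilon)$ outside a hypersurface $S$. Rothstein's theorem makes it jointly meromorphic outside $\mathbb C\times S$. It already extends across an open part of every component of $\mathbb C\times S$, so it extends everywhere by Levi's theorem. See [S] for both theorems. $\Box$

From now on we assume the Painlevé property. Let $M$ be the set of all meromorphic solutions $\varphi=(\varphi(z),\varepsilon)$ of (2.1), including those with a pole at $z=0$. For $a\in\mathbb C$, let $U_a$ be the set of solutions holomorphic at $a$. Evaluation at $a$ identifies $U_a$ with $\mathbb C^{m+1}$.

The transition maps are obtained by continuing solutions along paths that avoid the poles, so they are holomorphic and defined on open sets. Any two solutions lie in a common $U_a$, and countably many $U_a$ cover $M$. Hence $M$ is a connected complex manifold. By (A3), $\Omega=dx_1\wedge\dots\wedge dx_m\wedge d\varepsilon$ is a nowhere vanishing holomorphic form on $M$.

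The groups $\mathbb C$ and $\mathbb C^*$ act holomorphically on $M$ by
$$\Phi_a\varphi=(\varphi(z+a),\varepsilon),\qquad \lambda\cdot\varphi=\bigl((\lambda^{p_i}\varphi_i(\lambda z))_i,\lambda\varepsilon\bigr).$$
Their generators are $X$ and the Euler field $\Lambda$. A function $g$ has *weight* $k$ if $g(\lambda\cdot\varphi)=\lambda^kg(\varphi)$. The field $X$ raises weights by one. The form $\Omega$ is invariant under the flow and has weight
$$N=1+p_1+\dots+p_m.$$

By Lemma 2.1, the functions $x_i=\varphi_i(0)$ are meromorphic on $M$. The union of their polar sets is the hypersurface $\Theta=M\setminus U_0$. Let $\tau$ be a reduced local equation of $\Theta$. The *multiplicity* of a pole $a$ of $\varphi$ is the order of $\tau(\Phi_z\varphi)$ at $z=a$.

We list the poles with multiplicity so that $|z_1|\le|z_2|\le\cdots$, and put $|z_j|=\infty$ if there are fewer than $j$ poles. By Rouché's theorem, each $|z_j|:M\to[0,\infty]$ is continuous. The number $n(r,\varphi)$ of poles in $|z|\le r$, counted with multiplicity, is locally bounded in $\varphi$.

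### 2.2 Laurent series and rational solutions

**Lemma 2.2.** There is a constant $C$ such that, for all $\varphi$ and $z$,
$$\|\varphi(z)\|\le C\bigl(h(\varphi)+\operatorname{dist}(z,\text{poles of }\varphi)^{-1}\bigr).\tag{2.2}$$

**Proof.** We use the rescaling argument of Brody and Zalcman. If (2.2) fails, translation and scaling give solutions $\varphi_j$ that are holomorphic on $|z|\le r_j$, with $r_j\to\infty$, $\|\varphi_j(0)\|=1$ and $h(\varphi_j)\to0$.

Let $a_j$ maximize $(r_j-|z|)\|\varphi_j(z)\|$, and put $\lambda_j=\|\varphi_j(a_j)\|\ge1$. The solutions $\psi_j=\lambda_j^{-1}\cdot\Phi_{a_j}\varphi_j$ satisfy $\|\psi_j(0)\|=1$, $h(\psi_j)\to0$, and $\|\psi_j\|\le2$ on $|z|\le r_j/2$. A subsequence converges to a bounded entire solution. This is a nonzero constant solution with $h=0$, contrary to (A2). $\Box$

By (2.2), the poles of $\varphi_i$ have order at most $p_i$. Hence, as $\lambda\to0$, the solution $\lambda\cdot\varphi$ converges in $U_1$ to a fixed point
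$$\varphi_c=\bigl((c_iz^{-p_i})_i,\,0\bigr),\qquad f_i(c)+p_ic_i=0.$$
The set of these balances $c$ is algebraic, and it is bounded by (2.2). It is therefore finite.

Let $k_0$ be the largest multiplicity of a pole of any $\varphi_c$. Multiplicity at $z=0$ is upper semicontinuous and invariant under scaling, so every pole of every solution has multiplicity at most $k_0$. Thus
$$\ell=h+|z_{k_0+1}|^{-1}$$
is a finite continuous function on $M$, and $\ell(\lambda\cdot\varphi)=|\lambda|\ell(\varphi)$. Put $\mathcal C=\{\ell=0\}$ and $M^\circ=M\setminus\mathcal C$.

**Lemma 2.3.** The function $\ell$ is proper. Moreover, the following are equivalent:

- $\varphi\in\mathcal C$;
- $h(\varphi)=0$ and $\varphi$ has finitely many poles;
- $\lambda\cdot\varphi$ converges as $\lambda\to\infty$.

In particular, $\mathcal C$ is invariant under the flow.

**Proof.** Fix $k_0+1$ disjoint open disks in the unit disk. If $\ell(\varphi)\le1$, one of them contains no pole, and (2.2) bounds $\varphi$ at its center $a$. So $\{\ell\le1\}$ is a closed subset of a finite union of compact subsets of charts $U_a$.

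Suppose that $h(\varphi)=0$ and that $\varphi$ has finitely many poles. Then $\varphi_i=O(|z|^{-p_i})$ at infinity by (2.2), so $\lambda\cdot\varphi$ tends to some $\varphi_c$ as $\lambda\to\infty$. Whenever this limit exists, homogeneity gives $\ell(\varphi)=0$. The remaining implication is the definition of $\ell$. $\Box$

### 2.3 The compactified space of initial conditions

By Lemma 2.3, $\mathbb C^*$ acts properly on $M^\circ$ with a compact quotient $\varpi:M^\circ\to D$. Let $L\subset D$ be the image of $\{\varepsilon=0\}$. We identify $E=D\setminus L$ with $\{\varepsilon=1\}\subset M$. This is the space of initial conditions of (1.1). Let $\mathcal O_k$ be the sheaf on $D$ of holomorphic functions of weight $k$.

**Proposition 2.4.**

**(i)** $D$ is projective with cyclic quotient singularities. It has an ample line bundle with a metric whose curvature pulls back to a smooth semipositive form on $M^\circ$ with kernel $\mathbb C\Lambda$.

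**(ii)** $M$ is quasi-projective, and the $\mathbb C^*$-action and $\varpi$ are algebraic.

**(iii)** $D$ is rational and contains $\mathbb C^m$ as a Zariski open set. The divisor $L$ is prime and nef, $\mathcal O_k=\mathcal O_D(kL)$, and $K_D\sim-NL$.

**Proof.** (i) Let $P=\max p_i$. On $U_0$, define
$$\Psi(\varphi)=P\sum_j\log^+\frac1{|z_j|}+\frac1{4\pi}\int_0^{2\pi}\log\bigl(1+|\varphi(e^{i\theta})|^2\bigr)d\theta+|\varepsilon|^2+h^{2d}.$$
For a coordinate ball $V\subset M$, choose a holomorphic equation $T(z,\varphi)$ on $\mathbb C\times V$ for the pullback of $\Theta$ by the flow. The functions $T^P\varphi_i(z)$ are holomorphic. By Jensen's formula,
$$\Psi+P\log|T(0,\varphi)|=\frac1{4\pi}\int_0^{2\pi}\log\Bigl(|T|^{2P}\bigl(1+|\varphi(z)|^2\bigr)\Bigr)\Big|_{z=e^{i\theta}}d\theta+|\varepsilon|^2+h^{2d}.$$
The right side is continuous and plurisubharmonic (psh). It is strictly psh, because $(\varphi(z),\varepsilon)$ are local coordinates for every $z$ on an arc without poles. Thus $\Psi$ defines a continuous, strictly positive, $S^1$-invariant metric on $\mathcal O(P\Theta)$. Richberg's theorem [D1] and averaging over $S^1$ give a smooth such metric $\widetilde\Psi$ with $|\widetilde\Psi-\Psi|\le1$.

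The moment map $\mu=\frac{d}{dt}\big|_{t=0}\widetilde\Psi(e^t\cdot\varphi)$ extends smoothly to $M$ and increases strictly along nontrivial $\mathbb R_{>0}$-orbits. The convex function $t\mapsto\widetilde\Psi(e^t\cdot\varphi)+P\log|T(0,\varphi)|$ is defined by continuity for all $\varphi\in V$. Its derivative is $\mu(e^t\cdot\varphi)$, and it is at least
$$\frac P{2\pi}\int_0^{2\pi}\log|T(e^{t+i\theta},\varphi)|\,d\theta+e^{2dt}h(\varphi)^{2d}-1.$$
For $\varphi\in M^\circ$, either $h>0$ or $T(\cdot,\varphi)$ has infinitely many zeros. So this bound is superlinear in $t$, and $\mu(e^t\cdot\varphi)\to\infty$.

For an integer $k>\max_c\mu(\varphi_c)$, it follows that $D=\mu^{-1}(k)/S^1$ is a Kähler quotient. Its orbifold Kähler form is the curvature of the bundle induced by $\mathcal O(P\Theta)$ twisted by the character of weight $k$. Baily's embedding theorem [B] gives (i).

(ii) Apply the same construction to $M\times\mathbb C$, with a second constant $\varepsilon'$ of weight one included in $h$ and with $|\varepsilon'|^2$ added to $\Psi$. The quotient is a projective variety $\overline M=M\sqcup D$. The action of $\mathbb C^*$ on $M$ extends to $\overline M$ and to its ample bundle, so it is algebraic. The holomorphic map $\varpi$ sends $\varphi$ to $\lim_{\lambda\to\infty}\lambda\cdot\varphi$, so it is algebraic too.

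(iii) Since $f\ne0$, the $p_i$ have no common divisor. The action on the connected manifold $\{\varepsilon=0\}$ is therefore faithful, and the action on $M^\circ$ is free outside a set of codimension two. Hence $g\mapsto g/\varepsilon^k$ identifies $\mathcal O_k$ with $\mathcal O_D(kL)$. The form $\varepsilon^{-N}\iota_\Lambda\Omega$ descends to $D$ with divisor $-NL$.

The functions $x_i/\varepsilon^{p_i}$ are meromorphic on $D$, hence rational, and they identify $E\setminus\Theta$ with $\mathbb C^m$. Finally, the proof of (i) shows that a fixed class plus $kL$ is ample for all large $k$. So $L$ is nef. $\Box$

### 2.4 Cohomology of low weight

**Proposition 2.5.** Let $k\ge0$. Every global section of $\mathcal O_k$ extends to $M$, and $H^q(D,\mathcal O_k)=0$ for $q>k$.

**Proof.** We use algebraic cohomology. The group $H^q(D,\mathcal O_k)$ is the part of weight $k$ of $H^q(M^\circ,\mathcal O)$.

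By Sec.2.2, $M$ is the union of the attracting cells of the fixed points $\varphi_c$, and $\mathcal C$ is the union of their repelling cells. These cells are affine spaces [BB]. Ordering them by $\mu(\varphi_c)$ gives filtrations by closed subsets.

Let $S$ be a cell of codimension $e$ with normal bundle $\mathcal N$. The local cohomology of $\mathcal O$ along $S$ is concentrated in degree $e$. It has a filtration with quotients
$$\Gamma(S,\operatorname{Sym}^j\mathcal N\otimes\det\mathcal N),\qquad j\ge0.$$

For a repelling cell, functions on $S$ have weights $\le0$ and the generators of $\mathcal N$ have weights $\le-1$. Also $e\ge1$, because $\varepsilon$ vanishes on $S$. So the local cohomology along $\mathcal C$ has only negative weights, and $H^q(M,\mathcal O)$ agrees with $H^q(M^\circ,\mathcal O)$ in weights $k\ge0$.

For an attracting cell, the signs are reversed and all weights are at least $e$. Hence all weights of $H^q(M,\mathcal O)$ are at least $q$. $\Box$

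## 3 The density of poles

In Sec.3 and Sec.4 we also assume quadratic growth. The facts on psh functions used below can be found in [D1, D2, Kl].

### 3.1 A uniform bound

**Lemma 3.1.** There is a constant $C$ such that $n(r,\varphi)\le C\max(\|\varphi(0)\|,|\varepsilon|)^2r^2$ for all $\varphi\in U_0$ and $r>0$.

**Proof.** By Jensen's formula, $\sum_j\log^+|\zeta/z_j|$ is psh in $(\varphi,\zeta)\in U_0\times\mathbb C$. By Kiselman's minimum principle,
$$\psi_k=\inf_{r>0}\Bigl(\sum_j\log^+\frac r{|z_j|}-k\log r\Bigr)=-\sum_{j\le k}\log|z_j|$$
is psh on $U_0=\mathbb C^{m+1}$, or identically $-\infty$. Put $v_k=\psi_k/k+\frac12\log k$. Since $v_k(\lambda\cdot\varphi)=v_k(\varphi)+\log|\lambda|$, the restriction of $v_k$ to $\{\varepsilon=1\}$ belongs to the Lelong class of $\mathbb C^m$.

Multiplicities are at most $k_0$. So quadratic growth gives $|z_j|\ge c(\varphi)\sqrt j$ on a non-pluripolar set, and $\sup_kv_k<\infty$ there. By a theorem of Siciak [Kl, Sec.5.2], a family in the Lelong class with this property is locally uniformly bounded above. The $S^1$-action and the maximum principle in $\varepsilon$ then give $v_k\le C$ on the unit polydisk of $\mathbb C^{m+1}$.

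As $-\log|z_k|\le\psi_k/k$, we obtain $|z_k|\ge e^{-C}\sqrt k$ on that polydisk. Scaling gives the result. $\Box$

### 3.2 An invariant metric

Define
$$\rho_0(\varphi)=\limsup_{r\to\infty}\frac1{r^2}\int_1^r\frac{n(t,\varphi)}t\,dt.$$
This function is invariant under the flow and satisfies $\rho_0(\lambda\cdot\varphi)=|\lambda|^2\rho_0(\varphi)$. By Lemma 3.1, its upper semicontinuous regularization $\rho_0^*$ is finite and psh on $U_0$. By invariance, the same holds on $M$.

Put $\rho=\rho_0^*+h^2$. For every local holomorphic function $g$, the function $|e^g|^2\rho=\rho(e^{g(\varphi)}\cdot\varphi)$ is psh. Therefore $u_0=\log\rho$ is psh.

**Proposition 3.2.** All Lelong numbers of $u_0$ on $M^\circ$ are zero. Hence $\rho^{-A}$ is locally integrable on $M^\circ$ for every $A>0$.

**Proof.** Suppose that the set $Y\subset M^\circ$ where the Lelong number is at least some $c>0$ is nonempty. It is closed and invariant under both actions, and $\rho_0=h=0$ on it. On $Y$ put $\delta=|z_{k_0+1}|=1/\ell$. The set $Y_1=Y\cap\{\delta=1\}$ is compact.

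We claim that for each $K$ there is $\psi\in Y_1$ with $\delta(\Phi_z\psi)\le2$ for all $|z|\le K$. Suppose not, and fix $\varphi\in Y$. By scaling, we find points $a_0=0,a_1,a_2,\dots$ such that $\delta_j=\delta(\Phi_{a_j}\varphi)$ satisfies
$$|a_{j+1}-a_j|\le K\delta_j,\qquad\delta_{j+1}>2\delta_j.$$
Then $|a_j|\le K\delta_j$, so
$$n(\delta_j,\varphi)\le n\bigl((K+1)\delta_j,\Phi_{a_j}\varphi\bigr)\le\max_{Y_1}n(K+1,\cdot).$$
Since $\delta_j\to\infty$, the solution $\varphi$ has finitely many poles. This contradicts Lemma 2.3 and proves the claim.

By compactness, some $\psi\in Y_1$ satisfies $\delta(\Phi_z\psi)\le2$ for all $z$. Every closed disk of radius $2$ contains a pole of $\psi$, so $\rho_0(\psi)>0$. This is a contradiction. The last assertion is Skoda's theorem. $\Box$

A *potential of degree* $a\ge0$ is a psh function $u\not\equiv-\infty$ on $M^\circ$ with
$$u(\lambda\cdot\varphi)=u(\varphi)+a\log|\lambda|^2.$$
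Such functions correspond to semipositive singular metrics on $aL$. For example, $u_0$ has degree one, and $\log|g|^2$ has degree $k$ for a nonzero section $g$ of $\mathcal O_k$.

**Lemma 3.3.** Every potential is invariant under the flow. In particular, every global section of $\mathcal O_k$ is a first integral.

**Proof.** The restriction $\nu$ of the measure $|\Omega|^2$ to $\{\rho<1\}\cap M^\circ$ is invariant under the flow. By Prop.3.2, the volume of $\{1\le\ell<2,\ \rho<4^{-j}\}$ decays faster than any power of $2^{-j}$ as $j\to\infty$. Rescaling the shells $\{2^j\le\ell<2^{j+1}\}$, $j\in\mathbb Z$, shows that $\int\ell^A\,d\nu<\infty$ for all $A\ge0$.

Let $u$ be a potential of degree $a$. Then $v=e^u\le C\ell^{2a}$, so $v$ and $v^2$ are $\nu$-integrable. Each of them is at most its average over the flow times $|z|<r$, and has the same integral as that average. So each equals its average almost everywhere.

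Thus $z\mapsto v(\Phi_z\varphi)$ has mean $v(\varphi)$ and variance zero on $|z|<r$, for $\nu$-almost every $\varphi$. Since $r$ is arbitrary, scaling gives $v(\Phi_z\varphi)=v(\varphi)$ almost everywhere on $\mathbb C\times M^\circ$. Both sides are psh, so they agree everywhere. $\Box$

## 4 Construction of first integrals

### 4.1 Tools from complex geometry

For a psh function $\vartheta$, let $\mathcal I(\vartheta)$ be the ideal of germs $g$ such that $|g|^2e^{-\vartheta}$ is locally integrable. The following theorems will be used. In (T2) and (T3), $(W,\omega)$ is a compact Kähler manifold of dimension $m$, and $G$ is a line bundle on $W$ with a singular metric $e^{-\vartheta}$, where $\vartheta$ is locally psh.

**(T1)** Strong openness [GZ]. Locally, $\mathcal I(\vartheta)=\mathcal I((1+\delta)\vartheta)$ for small $\delta>0$.

**(T2)** Hard Lefschetz [DPS]. The product with $\omega^q$ maps $H^0(\Omega_W^{m-q}\otimes G\otimes\mathcal I(\vartheta))$ onto $H^q(K_W\otimes G\otimes\mathcal I(\vartheta))$.

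**(T3)** Extension [ZZ, Thm.1.1]. Let $\psi$ be integrable and bounded above on $W$. Suppose that $i\partial\bar\partial(\vartheta+t\psi)\ge0$ for $t=1$ and for some $t>1$. Then, for all $q$, the following map is surjective:
$$H^q(K_W\otimes G\otimes\mathcal I(\vartheta))\to H^q\bigl(K_W\otimes G\otimes\mathcal I(\vartheta)/\mathcal I(\vartheta+\psi)\bigr).$$

**(T4)** Generic nefness [O], [LMPTX, Thm.4.1]. Consider a projective $\mathbb Q$-factorial log canonical variety with nef anticanonical class. If $\mathcal E$ is a saturated subsheaf of a reflexive tensor power of its cotangent sheaf, then $-c_1(\mathcal E)$ is pseudoeffective.

**(T5)** Kawamata's theorem [Ka], [F, Thm.1.1], in a special case. If the anticanonical divisor of a projective klt variety is nef, and its Iitaka dimension equals its numerical dimension, then it is semiample.

**(T6)** Good minimal models [OA, HJL]. A projective klt pair $(W,\Delta)$ with $K_W+\Delta$ pseudoeffective has a minimal model on which the log canonical divisor is semiample.

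Since $D$ is an orbifold, we apply (T2) and (T3) on a projective log resolution $\pi:D'\to D$. Choose $r_0$ such that $r_0L$ is Cartier. For $k\ge1$ with $k\equiv1\pmod{r_0}$, put
$$G_k=\lceil(k+N)\pi^*L\rceil=(k+N)\pi^*L+\Gamma,\qquad\mathcal F_k=\mathcal O_{D'}(K_{D'}+G_k).$$
The divisor $\Gamma$ is exceptional, has coefficients in $[0,1)$, and does not depend on $k$. We write $|\tau_G|$ for the absolute value of a local equation of a $\mathbb Q$-divisor $G$.

A potential $u$ of degree $a$ has local representatives $u-(a/r_0)\log|g_0|^2$ on $D$ and $D'$, where $g_0$ is a local generator of $\mathcal O_{r_0}$. We denote them by $u$ as well. On $D'$, put
$$\mathcal J'(u)=\mathcal I(u+\log|\tau_\Gamma|^2).$$
Let $\mathcal J_k(u)\subset\mathcal O_k$ be the part of weight $k$ of the ideal $\mathcal I(u)$ on $M^\circ$.

**Lemma 4.1.**

**(i)** There is $C_0\ge1$ with the following property for every potential $u$. If $e^{-C_0u}$ is locally integrable on $D'$ outside a closed set $Z$, then $\mathcal J'(u)$ is trivial outside $Z$, and $\mathcal I(u)$ is trivial outside $\varpi^{-1}\pi(Z)$. Moreover, $e^{-Au_0}$ is locally integrable on $D'$ for all $A>0$.

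**(ii)** For all $q$,
$$H^q(D',\mathcal F_k)=H^q(D,\mathcal O_k),\qquad H^q\bigl(D',\mathcal F_k/\mathcal J'(u)\mathcal F_k\bigr)=H^q\bigl(D,\mathcal O_k/\mathcal J_k(u)\bigr).$$

**(iii)** If $u$ has degree $0<a<N+1$, then both of the following maps are surjective:
$$H^0(D',\Omega_{D'}^{m-q}(G_k))\to H^q(D',\mathcal F_k)\to H^q\bigl(D',\mathcal F_k/\mathcal J'(u)\mathcal F_k\bigr).$$

**Proof.** (i) Consider on $D'$ a smooth volume $dV$, the measure $|\tau_\Gamma|^{-2}dV$, and the pullback of an orbifold volume of $D$. Quotient singularities are klt, so each of the three has a density comparable to a monomial $\prod|y_i|^{2c_i}$ with all $c_i>-1$. The density of any one of them with respect to another is therefore in $L^{1+\delta}$ for some $\delta>0$. Now apply Hölder's inequality and Prop.3.2.

(ii) Write a meromorphic $m$-form over an open subset of $D$ as $g\varepsilon^{-k-N}\iota_\Lambda\Omega$, with $g$ of weight $k$. By a change of variables, it is a section of $\mathcal J'(u)\mathcal F_k$ exactly when $|g|^2e^{-u}$ is locally integrable on $M^\circ$. Thus $\pi_*(\mathcal J'(u)\mathcal F_k)=\mathcal J_k(u)$.

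To treat the higher direct images, take an effective exceptional divisor $Q$ with $-Q$ relatively ample. Over a small Stein open set $V\subset D$, add to $u+\log|\tau_\Gamma|^2$ a strictly psh function on $V$ and a small multiple of $\log\|\tau_Q\|^2$, for a suitable smooth metric on $\mathcal O(Q)$. This gives a strictly positive metric on $G_k$ over $V$. By (T1), its multiplier ideal is still $\mathcal J'(u)$. Nadel's vanishing theorem on the weakly pseudoconvex manifold $\pi^{-1}(V)$ [D2] shows that the higher direct images vanish. Applying these facts to $u$ and to the potential $0$ gives (ii).

(iii) Put $u_1=\max(u/a,u_0)$, and give $G_k$ the metric $\vartheta=(k+N)u_1+\log|\tau_\Gamma|^2$. By (i), all powers of $e^{-u_1}$ are locally integrable and $\mathcal I(\vartheta)$ is trivial. So (T2) gives the first surjection.

The function $\psi=u-au_1\le0$ is globally defined on $D'$, and $\vartheta+t\psi$ is psh for $1\le t\le(N+1)/a$. By (T1) and Hölder's inequality, $\mathcal I(\vartheta+\psi)=\mathcal J'(u)$. So (T3) gives the second surjection. $\Box$

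### 4.2 Vanishing orders of differential forms

Let $\mathfrak B$ be the set of effective $\mathbb Q$-divisors $G$ on $D$ such that $cL-G$ is pseudoeffective for some $c>0$. Choose finitely many members whose numerical classes span the same space as $\mathfrak B$, and let $B\in\mathfrak B$ be their sum.

Since $D'$ is rational, numerical and $\mathbb Q$-linear equivalence coincide. Hence, for each $G\in\mathfrak B$, the divisor $cB-G$ is $\mathbb Q$-linearly equivalent to an effective one when $c$ is large.

For $y\in D'$, let $\operatorname{ord}_y$ be the order of vanishing at $y$. For a $\mathbb Q$-divisor $G$ on $D$, put $\operatorname{ord}_yG=\operatorname{mult}_y\pi^*G$. For fixed $G$, this is bounded in $y$.

**Lemma 4.2.** Let $Z\subset D'$ be an algebraic set, let $\sigma>0$, and let $\eta>0$ be rational. Suppose that, for all $y\in Z$,
$$\eta\operatorname{ord}_yB\le\sigma/2,\qquad\operatorname{ord}_yG\ge\sigma\ \text{ for every effective }G\sim_{\mathbb Q}L+\eta B.\tag{4.1}$$
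Then, for large $k$, every global section of $\Omega^j_{D'}(G_k)$ vanishes to order at least $k\sigma/2-C$ at every point of $Z$. Here $C$ is independent of $k$.

**Proof.** Such a section is a rational $j$-form on $D$ whose only pole is $L$, of order at most $k'=k+N$. Among these forms, for all $k$ together, choose a basis $\alpha_1,\dots,\alpha_r$ of their span over $\mathbb C(D)$. Let $\mathcal E$ be the saturated subsheaf of the reflexive $j$-forms that they determine.

Let $c_0$ be the sum of the pole orders of the $\alpha_i$ along $L$. The rational section $\alpha_1\wedge\dots\wedge\alpha_r$ of $\det\mathcal E$ has divisor $B_0-c_0L$ with $B_0$ effective. By (T4), $B_0\in\mathfrak B$. Choose $c_1$ and an effective $B_1$ with $c_1B\sim_{\mathbb Q}B_0+B_1$.

Write a section of $\Omega^j_{D'}(G_k)$ as $\alpha=\sum\xi_i\alpha_i$ with $\xi_i\in\mathbb C(D)$. Replacing $\alpha_i$ by $\alpha$ in the determinant multiplies it by $\xi_i$. Hence, if $\xi_i\ne0$,
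$$\operatorname{div}\xi_i+B_0+k'L\ge0.$$
When $k'\eta\ge c_1$, the divisor
$$\operatorname{div}\xi_i+B_0+k'L+B_1+(k'\eta-c_1)B$$
is effective and $\mathbb Q$-linearly equivalent to $k'(L+\eta B)$. By (4.1),
$$\operatorname{ord}_y\xi_i+k'\operatorname{ord}_yL\ge k'\sigma/2-C.$$
The orders of the fixed forms $\alpha_i$ are bounded below, and $G_k\ge k'\pi^*L$. The lemma follows. $\Box$

### 4.3 The cohomology class of the vector field

**Lemma 4.3.** Let $u$ be a potential. Suppose that the zero set $Y\subset M^\circ$ of $\mathcal I(u)$ is nonempty and contained in $\{h=0\}$. Then $H^1(D,\mathcal O_1/\mathcal J_1(u))\ne0$.

**Proof.** The set $Y$ is invariant under scaling, and under the flow by Lemma 3.3.

Take the ample bundle of Prop.2.4(i), with transition functions $g_{ab}$ and local potentials $\phi_a$, so that $\phi_a-\phi_b=\log|g_{ab}|^2$. Regard these as functions of weight zero on $M^\circ$. Then $Xg_{ab}/g_{ab}$ is a 1-cocycle with values in $\mathcal O_1$.

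Suppose that its class in $H^1(D,\mathcal O_1/\mathcal J_1(u))$ is zero. After refining the cover, $Xg_{ab}/g_{ab}=\beta_a-\beta_b$ on $Y$, with $\beta_a$ holomorphic of weight one. Thus $\beta=X\phi_a-\beta_a$ is a well-defined continuous function of weight one on $Y$. Along an orbit $z\mapsto\Phi_z\varphi$ in $Y$,
$$\frac{\partial\beta}{\partial\bar z}=\gamma,\qquad\text{where }\gamma=\bar XX\phi_a.$$

The function $\gamma$ is homogeneous of degree two. It vanishes only at points where $X=c\Lambda$ for some $c\in\mathbb C$. At such a point, $(1-cz)\varphi_i'=cp_i\varphi_i$ for all $i$, so $\varphi$ has at most one pole. By Lemma 2.3, this does not happen on $Y$. Since $Y/\mathbb C^*$ is compact, $|\beta|^2\le C\gamma$ on $Y$.

Let $S(r)>0$ be the integral of $\gamma$ over $|z|<r$ along one orbit. Stokes' formula and the Cauchy–Schwarz inequality give $S(r)^2\le CrS'(r)$. So $(1/S)'\le-1/(Cr)$ for all $r\ge1$, which is impossible for a positive function $S$. $\Box$

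Put $\kappa=N+\frac12$. The two inequalities $N<\kappa<N+1$ will both be needed.

**Proposition 4.4.** For every sufficiently small rational $\eta>0$, there is an effective divisor $\Delta\sim_{\mathbb Q}\kappa(L+\eta B)$ such that $(D,\Delta)$ is klt.

**Proof.** **Step 1. Choice of a potential.** Fix a rational $b>0$ such that $bL-B$ is pseudoeffective, and a semipositive singular metric on it with local potential $w$. Put $\sigma=1/(2C_0\kappa)$. Take $\eta$ so small that

- $\kappa(1+b\eta)<N+1$,
- $\eta\operatorname{ord}_yB\le\sigma/2$ for all $y\in D'$,
- $e^{-2C_0\kappa\eta w}$ is locally integrable on $D'$.

For sufficiently divisible $j$, a basis $\{g_i\}$ of $H^0(D,j(L+\eta B))$ defines a metric $v=j^{-1}\log\sum|g_i|^2$ on $L+\eta B$. The ideal $\mathcal I(2C_0\kappa v)$ on $D'$ can only grow when $j$ is replaced by a multiple. Fix $j>\kappa$ for which it is maximal, and let $Z$ be its zero set.

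Let $G\sim_{\mathbb Q}L+\eta B$ be effective. By maximality, $|\tau_{\pi^*G}|^{-4C_0\kappa}$ is not integrable near any $y\in Z$. Hence $2C_0\kappa\operatorname{ord}_yG\ge1$, and (4.1) holds.

The sum $v+\eta w$ is a potential of degree $1+b\eta$. Let $t>0$ be the supremum of the numbers $t'$ for which $e^{-t'(v+\eta w)}$ is locally integrable on $M^\circ$. We claim that $t>\kappa$.

Suppose that $t\le\kappa$, and put $u=t(v+\eta w)$. Its degree is less than $N+1$. By (T1) and the compactness of $D$, the zero set $Y$ of $\mathcal I(u)$ is nonempty. By the Cauchy–Schwarz inequality, $e^{-C_0u}$ is locally integrable on $D'\setminus Z$. Lemma 4.1(i) shows that the zero set of $\mathcal J'(u)$ lies in $Z$, and that $\varpi(Y)\subset\pi(Z)$.

For $k\equiv1\pmod{r_0}$, the Euler characteristic
$$\chi(k)=\chi\bigl(D',\mathcal F_k/\mathcal J'(u)\mathcal F_k\bigr)=\chi\bigl(D,\mathcal O_k/\mathcal J_k(u)\bigr)$$
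is a polynomial in $k$, because $\mathcal F_k=\mathcal F_1((k-1)\pi^*L)$. We compute it in two ways.

**Step 2. Large $k$.** On a smooth variety, a function that vanishes to sufficiently high order at every point of an algebraic set lies in any prescribed power of its ideal [ELS]. By Lemma 4.2, every global section of $\Omega_{D'}^{m-q}(G_k)$ therefore has coefficients in $\mathcal J'(u)$ when $k$ is large.

The product of such a section with $[\omega]^q$ lifts to $H^q(\mathcal J'(u)\mathcal F_k)$. So the surjective composite map in Lemma 4.1(iii) is zero. Hence $\chi(k)=0$ for large $k$, and the polynomial $\chi$ is zero.

**Step 3. The value $k=1$.** Let $g$ be a nonzero global section of any $\mathcal O_i$ with $i\ge1$, and let $G\in|iL|$ be its divisor. Applying (4.1) to $G/i+\eta B$ gives $\operatorname{ord}_yG>0$ on $Z$. So $g$ vanishes on $Y$. In particular $\varepsilon$ and the $I_j$ vanish on $Y$, and $Y\subset\{h=0\}$.

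In fact $g\in\mathcal I(u)$. Locally, $g^r\in\mathcal I(u)=\mathcal I((1+\delta)u)$ for some $r\ge2$ and small $\delta>0$. We have
$$|g|^2e^{-u}=\bigl(|g|^{2r}e^{-(1+\delta)u}\bigr)^{1/r}\bigl(e^{-t'u}\bigr)^{1-1/r},\qquad t'=1-\frac\delta{r-1}<1.$$
This is integrable by Hölder's inequality and the definition of $t$.

By Lemma 4.1, $H^q(D,\mathcal O_1)$ maps onto $H^q(D,\mathcal O_1/\mathcal J_1(u))$. The latter group is therefore zero for $q=0$ by what we have just shown, and zero for $q\ge2$ by Prop.2.5. For $q=1$, it is nonzero by Lemma 4.3. Thus $\chi(1)<0$. This contradicts Step 2 and proves $t>\kappa$.

**Step 4. Conclusion.** Since $w$ is locally bounded above, $e^{-\kappa v}$ is locally integrable on $M^\circ$. This means that $D$ with the linear system $|j(L+\eta B)|$ and coefficient $\kappa/j<1$ is klt. For a general member $G$, the Kollár–Bertini theorem [Ko, Sec.4] shows that $\Delta=(\kappa/j)G$ has the required property. $\Box$

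### 4.4 Semiampleness

**Theorem 4.5.** The divisor $L$ is semiample.

**Proof.** Take $\Delta$ from Prop.4.4. Since $K_D\sim-NL$,
$$K_D+\Delta\sim_{\mathbb Q}\tfrac12L+\kappa\eta B.$$
By (T6), there is a good minimal model $D_{\min}$. Let $\beta:\widetilde D\to D$ be a resolution that also dominates $D_{\min}$, and let $\alpha:\widetilde D\to S$ be the induced fibration. Then
$$\beta^*\bigl(\tfrac12L+\kappa\eta B\bigr)\sim_{\mathbb Q}\alpha^*A+Q,\tag{4.2}$$
where $A$ is ample on $S$, and $Q$ is effective and exceptional over $D_{\min}$.

On a general fiber $F$ of $\alpha$, the exceptional divisor $Q|_F$ is the only effective divisor in its $\mathbb Q$-linear class. So the effective divisor $\beta^*L|_F$ is exceptional over the fiber of $D_{\min}$. It is also nef, so it is zero by the negativity lemma. Thus $\beta^*L$ is vertical.

By flattening, we may replace $S$ and $\widetilde D$ by birational models such that $S$ is smooth, $\widetilde D$ is normal, and $\alpha$ is equidimensional. The pullback of $A$ remains big. By Zariski's lemma, the nef vertical divisor $\beta^*L$ equals $\alpha^*L_S$ for a nef $\mathbb Q$-divisor $L_S$.

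Since $bL-B$ is pseudoeffective, (4.2) shows that $(\frac12+\kappa\eta b)L_S-A$ has a pseudoeffective pullback. It is therefore pseudoeffective, and $L_S$ is big. The Iitaka dimension and the numerical dimension of $L$ are thus both $\dim S$. Now apply (T5) to $-K_D\sim NL$. $\Box$

## 5 Algebraic integrability

### 5.1 Divergence free systems

**Proof of Thm.1.1.** Assume (a). The divisor $L$ is semiample and its support is $D\setminus E$. Hence $\mathcal O(E)$ is finitely generated, and $E\to\operatorname{Spec}\mathcal O(E)$ is projective with connected fibers.

An element of $\mathcal O(E)$ has the form $g/\varepsilon^k$ with $g\in H^0(D,\mathcal O_k)$. By Lemma 3.3, it restricts to a polynomial first integral on $\mathbb C^m$. Conversely, a polynomial first integral has the same expression in every chart $U_a\cap E$, so it is regular on $E$. Thus $\mathcal O(E)=R$.

The form $dx_1\wedge\dots\wedge dx_m$ trivializes $K_E$. By adjunction, a general fiber $F$ is a smooth projective variety with trivial canonical bundle. It is not uniruled, so $\operatorname{Aut}^0(F)$ has no linear subgroup of positive dimension and is an abelian variety. The field $X$ is tangent to $F$, so it belongs to the Lie algebra of this group. This proves (c).

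Assume (c), and let $\varphi\in\mathbb C^m$ lie in a general fiber $F$. The functions $a\mapsto x_i(a\varphi)$ are rational on $\operatorname{Aut}^0(F)$. The solution through $\varphi$ is their restriction to $a=\exp(zX)$. This is (b).

Assume (b). The Painlevé property follows from Lemma 2.1. Abelian functions are quotients of theta functions, and a theta function restricted to a line is $O(e^{C|z|^2})$. So general solutions have $O(r^2)$ poles by Jensen's formula. This is (a). $\Box$

### 5.2 Hamiltonian systems

We now make the assumptions of Thm.1.2. Thus $m=2n$, $h=|\varepsilon|$ and $N=ns+1$. The form $\sum dx_i\wedge dx_{n+i}$ is preserved by the flow, so it is a symplectic form on every level set of $\varepsilon$ in $M$.

**Lemma 5.1.** $\dim\mathcal C\le n$.

**Proof.** The tangent space at $\varphi_c$ to a repelling cell is the sum of the negative weight spaces, and it is tangent to $\{\varepsilon=0\}$. The symplectic form has positive weight $s$, so this subspace is isotropic. $\Box$

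**Proof of Thm.1.3.** Write the divisor of Prop.4.4 as
$$\Delta=\kappa(L+\eta B)+\frac\kappa j\operatorname{div}\xi,\qquad\xi\in\mathbb C(D).$$
Each of the effective divisors $\Delta/\kappa$ and $L+\eta B$, together with the metric $\eta w$, defines a potential. The two potentials differ by $j^{-1}\log|\xi|^2$. By Lemma 3.3, $\xi$ is a rational first integral.

Suppose that $\xi$ is algebraic over $\mathbb C(H)$. Write $H=\widehat H/\varepsilon^{s+1}$, where $\widehat H$ is the homogenization. By (H), the set $\{\varepsilon=\widehat H=0\}\subset U_0$ is a transversal intersection away from the origin. Its dimension is $2n-1>n$, so it meets $M^\circ$ by Lemma 5.1.

Let $\operatorname{val}$ be the monomial valuation along this set with $\operatorname{val}(\varepsilon)=1$ and $\operatorname{val}(\widehat H)=s+1$. Its log discrepancy is $s+2$. It is trivial on $\mathbb C(H)$, so $\operatorname{val}(\xi)=0$. Since $(M^\circ,\varpi^*\Delta)$ is klt,
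$$ns+\tfrac32=\kappa\le\operatorname{val}(\varpi^*\Delta)<s+2.$$
This is false for $n\ge2$. $\Box$

**Proof of Thm.1.2.** **Step 1. The number of integrals.** By Thm.4.5, there is a finite tuple $J$ of sections of some $\mathcal O_k$, including $\varepsilon^k$, with no common zero on $M^\circ$. It extends to $M$ by Prop.2.5. By homogeneity and compactness,
$$C^{-1}\ell\le|J|^{1/k}\le C\ell.\tag{5.1}$$
So $J$ is proper on $M$, and its zero fiber is $\mathcal C$. Upper semicontinuity of the fiber dimension and scaling show that all its fibers have dimension at most $n$. Hence $R$ has transcendence degree at least $n$.

**Step 2. The density controls the size of a solution.** Since $J$ is constant on orbits, (5.1) shows that the orbits in $E$ are relatively compact and that $\ell(\Phi_z\varphi)\ge c\,\ell(\varphi)$ for all $z$.

On $E$ we have $\ell=1+|z_{k_0+1}|^{-1}$. So if $c\,\ell(\varphi)\ge2$, every closed disk of radius $2/(c\,\ell(\varphi))$ contains a pole of $\varphi$. This gives $\rho_0(\varphi)\ge c'\ell(\varphi)^2$. Therefore every subset of $E$ on which $\rho_0$ is bounded is relatively compact.

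**Step 3. Hamiltonian symmetries preserve the density.** Let $\omega_\Theta$ be the Chern form of a smooth metric on $\mathcal O(\Theta)$, and let $\|\tau\|$ be the norm of the canonical section. Both $n(1,\varphi)$ and the integral of $\bigl|\log\|\tau(\Phi_z\varphi)\|\bigr|$ over $|z|<1$ are locally bounded in $\varphi$.

Apply the Poincaré–Lelong formula along the orbit of $\varphi\in E$, with a cutoff that equals $1$ on $|z|\le r$ and $0$ on $|z|\ge r+1$. Since the orbit is relatively compact, we obtain
$$n(r,\varphi)=\int_{|z|<r}(z\mapsto\Phi_z\varphi)^*\omega_\Theta+O(r).\tag{5.2}$$

Let $I\in R$, and let $\Phi^I_t$ be the local flow of its Hamiltonian vector field on $E$. This field commutes with $X$. For small $t$, the map $\Phi^I_t$ is defined near the closure of the orbit of $\varphi$, and it sends that orbit to the orbit of $\Phi_t^I\varphi$. On this neighborhood, $(\Phi^I_t)^*\omega_\Theta-\omega_\Theta$ is exact. By (5.2) and Stokes' formula,
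$$n(r,\Phi^I_t\varphi)=n(r,\varphi)+O(r).$$
So $\rho_0$ is constant along the integral curves of $\Phi^I$.

**Step 4. Commutativity.** By Steps 2 and 3, the flow $\Phi^I$ is complete and its orbits are relatively compact. For $I'\in R$, the function $t\mapsto I'(\Phi^I_t\varphi)$ is entire and bounded, hence constant. Thus $\{I,I'\}=0$.

A Poisson commutative algebra on $\mathbb C^{2n}$ has transcendence degree at most $n$. With Step 1, that of $R$ is exactly $n$.

A general fiber $F$ of $E\to\operatorname{Spec}R$ is therefore a connected projective manifold of dimension $n$. Choose $n$ elements of $R$ that are local coordinates at its image. Their Hamiltonian vector fields are tangent to $F$, commute, and are independent at every point of $F$. So $F$ is an abelian variety and the Hamiltonian flows of $R$ are linear on it. The common level set of $R$ in $\mathbb C^{2n}$ is its affine part $F\setminus\Theta$. $\Box$
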